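\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}

\title{Uniform cohomology bounds for nef and pseudoeffective line bundles on a compact K\"ahler manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Dolbeault Laplacian of a Hermitian line bundle $L$ is a Pauli operator whose magnetic field is the curvature of $L$. On a compact K\"ahler manifold of dimension $n$ we bound the number of its low lying eigenvalues by an intersection number, assuming only a lower bound on the curvature. It follows that the $q$-th cohomology of the powers $L^k$ of a nef line bundle has dimension $O(k^{n-q})$. The same holds, with multiplier ideals, for any singular metric of semipositive curvature. This answers questions of Demailly and Matsumura for all compact K\"ahler manifolds. The proof rests on two tools:

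(i) a localization with Gaussians whose cost is absorbed into an increase of the magnetic field;

(ii) a count of the localized states by the index of a single Dirac operator, which requires no upper bound on the field or its derivatives.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notations}

Let $(X,\om)$ be a compact connected K\"ahler manifold of complex dimension $n$. The curvature of a unitary connection $\nabla$ on a Hermitian bundle $F$ is written $\Theta_F:=i\nabla^2$. Holomorphic bundles carry their Chern connection. If a metric $h$ on a holomorphic line bundle $L$ is locally given by $e^{-\varphi}$, then its curvature is $\Theta_h=\ddb\varphi$, and it represents the class
\[
 \alpha_L:=2\pi c_1(L).
\]
We also allow {\it singular} metrics, for which $\varphi$ is the sum of a plurisubharmonic and a smooth function. The multiplier ideal $\cI(h)$ consists of the holomorphic germs $f$ with $|f|^2e^{-\varphi}$ locally integrable.

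The bundle $L$ is {\it pseudoeffective} if it has a singular metric with $\Theta_h\ge0$. It is {\it nef} if for every $\e>0$ it has a smooth metric with $\Theta_h\ge-\e\om$. On a manifold that is not K\"ahler, any Hermitian form replaces $\om$ in this definition. The {\it numerical dimension} $\nu(L)$ of a nef bundle is the largest $j$ with $c_1(L)^j\neq0$ in real cohomology. A real $(1,1)$-class is called nef if it is a limit of K\"ahler classes.

We fix a Hermitian holomorphic vector bundle $E$. For smooth $h$, the Dolbeault Laplacian on $(n,q)$-forms with values in $E\otimes L$ satisfies the Bochner--Kodaira--Nakano formula
\begin{equation}\label{BKN}
 \Box:=\db\db^*+\db^*\db=\partial\partial^*+\partial^*\partial+[\Theta_{E\otimes L},\Lambda].
\end{equation}
Here $\partial$ is the $(1,0)$-part of the connection and $\Lambda$ is the adjoint of $\om\wedge\cdot\,$. If a real $(1,1)$-form $\gamma$ has eigenvalues $\gamma_1\le\dots\le\gamma_n$ relative to $\om$, then
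\begin{equation}\label{qsum}
 [\gamma,\Lambda]\ge\gamma_1+\dots+\gamma_q\qquad\text{on $(n,q)$-forms.}
\end{equation}
Let $N_q(\lambda)$ be the number of eigenvalues of $\Box$ in $[0,\lambda]$, counted with multiplicity. Writing $h^q:=\dim H^q$, Hodge theory gives $N_q(0)=h^q(X,K_X\otimes E\otimes L)$.

\subsection{Summary of previous results}

For every line bundle one has $h^q(X,E\otimes L^k)=O(k^n)$. If $L$ is nef and $X$ is {\it projective}, then
\begin{equation}\label{goal}
 h^q(X,E\otimes L^k)=O(k^{n-q})\qquad(k\to\infty).
\end{equation}
This follows from Fujita's vanishing theorem \cite{Fu} by induction on hyperplane sections, see \cite[Theorem 1.4.40]{Laz}. Matsumura \cite{Ma} proved the analogous estimate with multiplier ideals for pseudoeffective bundles, again on projective manifolds.

A K\"ahler manifold need not contain any hypersurface, so this induction is not available. Demailly's holomorphic Morse inequalities \cite{D85} give $h^q=o(k^n)$ for nef $L$ and $q\ge1$. Demailly asked whether (\ref{goal}) remains true when $X$ is not algebraic \cite{D96}, and Matsumura asked the same for his estimate. Both questions are discussed in \cite{WZ}.

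The closest earlier result is due to Berndtsson \cite{Be}. If $L$ has a {\it smooth semipositive} metric, then on any compact complex manifold he proved $N_q(\lambda)\le C(1+\lambda)^qk^{n-q}$ for $L^k$ and $\lambda\le k$. Wang and Zhou \cite{WZ} extended the resulting cohomology bound to metrics with algebraic singularities. Eigenvalue estimates for nef bundles are also the subject of the preprint \cite{Wu}, which we do not use.

Berndtsson's proof has two steps. The first shows that a normalized harmonic form has mass $O(r^{2q})$ in a ball of radius $r$. It needs only a lower bound on the curvature. The second turns this into a pointwise bound by a mean value inequality on the scale $k^{-1/2}$, and it needs an upper bound as well. A nef bundle may have no smooth semipositive metric \cite{DPS94}, and the definition gives no control from above on the curvature as $\e\to0$. A general singular metric presents the same difficulty.

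The estimate proved below
\begin{itemize}
\item has the optimal order $n-q$ in the curvature;
\item is not asymptotic, and has one constant for all line bundles;
\item involves the metric only through a lower bound on its curvature.
\end{itemize}

\subsection{Relation to the Pauli operator}

Erd\H os and Solovej \cite{ES04} showed that the density of zero modes of the three dimensional Pauli operator grows like the first power of the field strength, although scaling suggests the power $3/2$. The passage from $k^n$ to $k^{n-q}$ is a gain of the same kind, and we borrow their scheme.

They localize twice: first on a scale independent of the field strength, then on the magnetic lengthscale. An ordinary partition of unity on the second scale would cost an energy comparable to the gap between Landau levels. They use a grid of Gaussians instead, and absorb each Gaussian into the Dirac operator as an increase of the field \cite[Sections 8.2 and 10]{ES04}. This magnetic localization formula goes back to \cite{ES97}.

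In \cite{ES04} the localized operators are then compared with constant field operators. We have no regularity with which to make such a comparison. Instead we regard all the Gaussians as sections of {\it one} smooth line bundle, whose curvature is close to a large multiple of $\om$. The localized states become low energy states of one Dirac operator on $X$. This operator has a spectral gap, and the dimension of its kernel is a topological number.

The auxiliary bundle is in general not holomorphic. Such bundles were used to approximate K\"ahler classes by Laeng \cite{Lae} and Popovici \cite{Po}. Their Gaussian sections appear in Donaldson's work \cite{Do}, and the gap is of the type proved in \cite{BU}, \cite{MM}. What is new here is their use for a count that is uniform in the metric of $L$.

\subsection{Organization of the proof}

The results are stated in Section \ref{sec:main}. In Section \ref{sec:proof} we reduce them to two propositions. Proposition \ref{prop:spread} is Berndtsson's first step, in a form that covers singular metrics. It is proved in Section \ref{sec:first}. Proposition \ref{prop:count} replaces his second step and is proved in Section \ref{sec:second}. The Appendix treats harmonic forms for singular metrics and the passage from vector bundles to coherent sheaves.

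\medskip
{\it Convention:} The letters $C,c$ stand for positive constants that depend only on $(X,\om)$ and on the fixed Hermitian vector bundles. They never depend on $L$ or $h$. Functions are integrated against $\om^n/n!$, and $B(x,r)$ is the closed geodesic ball.

\section{Main Theorems}\label{sec:main}

\begin{theorem}[Uniform eigenvalue bound]\label{thm:eig}
Let $(X,\om)$ be a compact K\"ahler manifold and $E$ a Hermitian holomorphic vector bundle. There is a constant $C$ with the following property. Let $\lambda\ge1$, and let $L$ be any holomorphic line bundle with a smooth metric satisfying $\Theta_h\ge-\lambda\om$. Then for $0\le q\le n$
\begin{equation}\label{eq:eig}
 N_q(\lambda)\le C\lambda^q\int_X(\alpha_L+2\lambda\om)^{n-q}\wedge\om^q .
\end{equation}
\end{theorem}

\begin{theorem}[Singular metrics]\label{thm:sing}
Let $(X,\om)$ and $E$ be as above, and let $\mu\ge\lambda\ge1$. Let $L$ be a holomorphic line bundle such that $\alpha_L+\mu[\om]$ is nef, and let $h$ be a singular metric on $L$ with $\Theta_h\ge-\lambda\om$. Then for $0\le q\le n$
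\begin{equation}\label{eq:sing}
 h^q\big(X,K_X\otimes E\otimes L\otimes\cI(h)\big)
 \le C\lambda^q\int_X(\alpha_L+2\mu\om)^{n-q}\wedge\om^q ,
\end{equation}
where $C$ depends only on $(X,\om)$ and $E$.
\end{theorem}

The factor $K_X$ is removed by replacing $E$ with $K_X^{-1}\otimes E$. Taking $\lambda=1$ in Theorem \ref{thm:eig}, we obtain
\begin{equation}\label{eq:nef}
 h^q(X,E\otimes L)\le C\int_X(\alpha_L+2\om)^{n-q}\wedge\om^q
 \qquad\text{for every nef $L$.}
\end{equation}
For $L^k$ the right hand side is a polynomial in $k$ of degree at most $\min\{\nu(L),n-q\}$. This proves (\ref{goal}). In Appendix \ref{app:coh} we deduce the following more general statement.

\begin{corollary}[Nef bundles]\label{cor:nef}
Let $X$ be a compact complex manifold bimeromorphic to a K\"ahler manifold. Let $L$ be a nef line bundle and $\cF$ a coherent sheaf whose support has dimension at most $d$. Then for $0\le q\le d$
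\[
 h^q(X,\cF\otimes L^k)=O\big(k^{\min\{\nu(L),\,d-q\}}\big).
\]
\end{corollary}

Theorem \ref{thm:sing}, applied to $(L^k,h^k)$ with $\lambda=1$ and with $\mu$ a large fixed multiple of $k$, gives the next result at once.

\begin{corollary}[Pseudoeffective bundles]\label{cor:psef}
Let $X$ be compact K\"ahler, $E$ a holomorphic vector bundle, and $h$ any singular metric on $L$ with $\Theta_h\ge0$. Then for $0\le q\le n$
\[
 h^q\big(X,E\otimes L^k\otimes\cI(h^k)\big)=O(k^{n-q}).
\]
\end{corollary}

{\it Remarks.} (i) The exponents cannot be lowered in general. Let $X=M\times T$, where $M$ is projective of dimension $\nu$ and $T$ is any complex torus, and let $L$ be pulled back from an ample bundle on $M$. For large $k$ the K\"unneth formula gives $h^q(X,L^k)=\binom{n-\nu}{q}h^0(M,L^k)$. This has order $k^\nu$ whenever $\nu\le n-q$.

(ii) The estimate makes the second term of the Riemann--Roch formula usable. For a nef bundle on a compact K\"ahler manifold it gives
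\[
 h^0(X,L^k)\ge\frac{c_1(L)^n}{n!}\,k^n+\frac{c_1(X)\,c_1(L)^{n-1}}{2(n-1)!}\,k^{n-1}-O(k^{n-2}).
\]
Hence $L$ has Kodaira--Iitaka dimension at least $n-1$ if $c_1(X)\,c_1(L)^{n-1}>0$.

(iii) The two questions also make sense on an arbitrary compact complex manifold, and we do not settle them in that generality. The condition $d\om=0$ is essential for the construction of the auxiliary bundle.

\section{Proof of the Main Theorems}\label{sec:proof}

\subsection{Spaces of low energy}

Let $*$ be the complex linear Hodge operator. It maps $(n,q)$-forms with values in $E\otimes L$ isometrically, at each point, to sections of $G\otimes L$, where $G:=\Om_X^{n-q}\otimes E$.

We use the weighted form of (\ref{BKN}), see \cite{Si}, \cite{OT}, \cite{Be}. For a smooth metric, a smooth real function $w$ and a smooth $(n,q)$-form $u$ it states that
\begin{multline}\label{twist}
 \int w|\db{*u}|^2+\int\big\langle[w\Theta_{E\otimes L}-\ddb w,\Lambda]u,u\big\rangle\\
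 =\int w|\db u|^2+\int w|\db^*u|^2-2\,\mathrm{Re}\int\langle\db w\wedge\db^*u,u\rangle .
\end{multline}
The next definition records what we need from this identity.

\begin{definition}\label{def:low}
Let $h$ be a possibly singular metric on $L$ and let $P\ge1$. Let $Y$ be a finite dimensional space of square integrable $(n,q)$-forms with values in $E\otimes L$. We say that $Y$ has {\bf energy at most $P$} if $\db{*u}$ is square integrable for all $u\in Y$, and there is a linear map $T:Y\to Y$ with $\|T\|\le1$ such that
\begin{equation}\label{low}
 \int w|\db{*u}|^2-\int\big\langle[\ddb w,\Lambda]u,u\big\rangle
 \le P\int w\big(|u|^2+|Tu|^2\big)
\end{equation}
for all $u\in Y$ and all smooth $w\ge0$. All norms refer to $h$.
\end{definition}

\begin{lemma}\label{lem:smooth}
In the situation of Theorem \ref{thm:eig}, let $Y_q$ consist of the $\db$-closed $(n,q)$-forms in the spectral subspace $\{\Box\le\lambda\}$. Then $Y_q$ has energy at most $C\lambda$.
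\end{lemma}

\begin{proof}
The map $T:=\Box/\lambda$ is a contraction of $Y_q$. For $u\in Y_q$, integration by parts gives
\[
 \int\langle\db w\wedge\db^*u,u\rangle=\int w|\db^*u|^2-\int w\langle\Box u,u\rangle .
\]
So the right hand side of (\ref{twist}) is at most $2\,\mathrm{Re}\int w\langle\Box u,u\rangle\le\lambda\int w(|u|^2+|Tu|^2)$. On the left hand side we use $[\Theta_{E\otimes L},\Lambda]\ge-C\lambda$, which follows from (\ref{qsum}).
\end{proof}

The counterpart for singular metrics is proved in Appendix \ref{app:sing}.

\begin{lemma}\label{lem:sing}
Let $\lambda\ge1$ and let $h$ be a singular metric with $\Theta_h\ge-\lambda\om$. Then $H^q(X,K_X\otimes E\otimes L\otimes\cI(h))$ is isomorphic to a space of $(n,q)$-forms of energy at most $C\lambda$.
\end{lemma}

\subsection{Separation into two lengthscales}

The first localization takes place on the scale $P^{-1/2}$. It shows that below this scale a form of low energy is spread out as if along $q$ complex directions.

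\begin{proposition}[Spreading]\label{prop:spread}
If $Y$ has energy at most $P$, then for all $u\in Y$, $x\in X$ and $r>0$
\[
 \|\db{*u}\|^2\le2P\|u\|^2,\qquad \int_{B(x,r)}|u|^2\le C(Pr^2)^q\|u\|^2 .
\]
\end{proposition}

The second takes place on a shorter scale $t^{-1/2}$, which will play the role of the magnetic lengthscale.

\begin{proposition}[Counting]\label{prop:count}
Fix a Hermitian holomorphic vector bundle $G$. Let $t\ge1$, $m>0$, and let $h$ be a smooth metric on $L$ with $\Theta_h\ge-t\om$. Let $V$ be a finite dimensional space of $W^{1,2}$ sections of $G\otimes L$ such that
\begin{equation}\label{hyp}
 \|\db v\|^2\le t\|v\|^2,\qquad \int_{B(x,t^{-1/2})}|v|^2\le m\|v\|^2
\end{equation}
for all $v\in V$ and $x\in X$. Then
\begin{equation}\label{count}
 \dim V\le Cm\int_X(\alpha_L+2t\om)^n .
\end{equation}
\end{proposition}

\subsection{Choice of the magnetic lengthscale}

We now prove Theorems \ref{thm:eig} and \ref{thm:sing} together. In the case of Theorem \ref{thm:eig} we set $\mu:=\lambda$, so that $\alpha_L+\mu[\om]$ is nef in both cases. Define
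\[
 a_j:=\int_X(\alpha_L+2\mu\om)^{n-j}\wedge\om^j>0,\qquad 0\le j\le n .
\]
We claim that every space $Y$ of $(n,q)$-forms of energy at most $P=C\lambda$ satisfies
\begin{equation}\label{claim}
 \dim Y\le C\lambda^qa_q .
\end{equation}

The class $\alpha_L+2\mu[\om]$ is K\"ahler. Choose a smooth metric $h_0$ for which $\Om:=\Theta_{h_0}+2\mu\om$ is a K\"ahler form, and write $h=h_0e^{-\psi}$. Then $\Om+\ddb\psi\ge0$, that is, $\psi$ is $\Om$-plurisubharmonic. On a compact K\"ahler manifold every such function is a decreasing limit of smooth $\Om$-plurisubharmonic functions \cite{D92}, \cite{BK}. Hence there are smooth metrics $h_l$ increasing to $h$ with $\Theta_{h_l}\ge-2\mu\om$. Since $Y$ is finite dimensional, we can fix $l$ so that
\[
 \|u\|_{h_l}^2\ge\tfrac12\|u\|_h^2\qquad\text{for all }u\in Y .
\]

The elements of $V:=*Y$ belong to $W^{1,2}$, because $\db$ has injective symbol on sections. By Proposition \ref{prop:spread} and $h_l\le h$, the hypotheses of Proposition \ref{prop:count} hold for the metric $h_l$, for every $t\ge\max\{4P,2\mu\}$, with $m=C(\lambda/t)^q$. Expanding the $n$-th power of $\alpha_L+2t[\om]=[\Om]+2(t-\mu)[\om]$, we obtain
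\begin{equation}\label{allt}
 \dim Y\le C\lambda^q\max_{0\le j\le n}t^{j-q}a_j
 \qquad\text{for all }t\ge C_0\mu ,
\end{equation}
with a constant $C_0\ge2$.

It remains to choose $t$. We have
\begin{equation}\label{KT}
 a_{j-1}\ge\mu a_j,\qquad a_j^2\ge a_{j-1}a_{j+1}.
\end{equation}
The first inequality holds because $\alpha_L+\mu[\om]$ is nef. The second is the Khovanskii--Teissier inequality for two K\"ahler classes \cite{Gr}. Thus the ratios $a_{j-1}/a_j$ are at least $\mu$ and are nondecreasing in $j$. Put $t_*:=a_{q-1}/a_q$ if $q\ge1$, and $t_*:=\mu$ if $q=0$. Then $t_*\ge\mu$, and the sequence $t_*^ja_j$ attains its maximum at $j=q$. Taking $t=C_0t_*$ in (\ref{allt}) proves (\ref{claim}).

Theorem \ref{thm:sing} follows from (\ref{claim}) and Lemma \ref{lem:sing}. For Theorem \ref{thm:eig}, note that $\db$ maps the spectral subspace $\{\Box\le\lambda\}$ of degree $q$ into $Y_{q+1}$, with kernel $Y_q$. Therefore
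\[
 N_q(\lambda)\le\dim Y_q+\dim Y_{q+1}\le C\lambda^qa_q .
\]
Here we used Lemma \ref{lem:smooth}, the bound $\lambda a_{q+1}\le a_q$ for $q<n$, and $Y_{n+1}=0$. \qed

\section{First localization: proof of Proposition \ref{prop:spread}}\label{sec:first}

\subsection{Coordinates and cutoff function}\label{sec:coord}

By compactness there is $0<r_0\le1$ with the following property. Each $x\in X$ is the center of holomorphic coordinates $z$, ranging over $\{|z|<4r_0\}$, in which
\begin{equation}\label{normal}
 |\om-\om_0|\le C|z|^2,\qquad \om_0:=\ddb|z|^2,
\end{equation}
and
\[
 \{|z|\le r/2\}\subset B(x,r)\subset\{|z|\le2r\}\qquad\text{for }r\le r_0 .
\]
We also fix a smooth nonincreasing function $\zeta$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$.

\subsection{The weighted estimate}

The first inequality of Proposition \ref{prop:spread} is (\ref{low}) with $w=1$. The second is trivial for $q=0$, so let $q\ge1$. The argument is a variant of the one in \cite{Be}.

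Fix $x$ and set $\rho:=\e P^{-1/2}$, where $0<\e\le r_0$ will be chosen at the end. Until then the constants do not depend on $\e$. For $0<r\le\rho$ we use the weight
\[
 w:=F(|z|^2),\qquad F(\sigma):=\int_\sigma^\infty\frac{\zeta(s/\rho^2)}{(s+r^2)^q}\,ds .
\]
It is smooth, nonnegative and supported in $\{|z|\le2\rho\}$. Since $(s+r^2)^{1/2}\le\sqrt5\,\rho$ on the support of the integrand, we have
\begin{equation}\label{wbound}
 w\le\sqrt5\,\rho\int_{|z|^2}^\infty\frac{ds}{(s+r^2)^{q+1/2}}\le C\rho\,(|z|+r)^{1-2q}.
\end{equation}

Write $\sigma=|z|^2$. Relative to $\om_0$, the form $-\ddb w$ has the eigenvalue $-F'$ with multiplicity $n-1$, and the eigenvalue $-F'-\sigma F''$. As $F''\ge0$, the sum of the $q$ lowest eigenvalues is
\begin{align*}
 -qF'-\sigma F''&=\frac{qr^2\,\zeta(\sigma/\rho^2)}{(\sigma+r^2)^{q+1}}
 +\frac{\sigma\,\zeta'(\sigma/\rho^2)}{\rho^2(\sigma+r^2)^q}\\
 &\ge c\,r^{-2q}\,\mathbf 1(|z|\le r)-C\rho^{-2q}.
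\end{align*}
All eigenvalues are bounded in modulus by $C(\sigma+r^2)^{-q}$. By (\ref{normal}) and the min-max principle, passing from $\om_0$ to $\om$ changes them by at most $C\sigma(\sigma+r^2)^{-q}$. On the support of $w$ this is at most $C\rho(|z|+r)^{1-2q}$.

We insert these bounds and (\ref{wbound}) into (\ref{low}). Using (\ref{qsum}) and $P\ge1$, we find for $\|u\|=1$ that
\begin{equation}\label{iter}
 r^{-2q}\int_{|z|\le r}|u|^2\le C\rho^{-2q}
 +CP\rho\int_{|z|\le2\rho}\frac{|u|^2+|Tu|^2}{(|z|+r)^{2q-1}} .
\end{equation}

For integers $l\ge0$ let $\rho_l:=2^{-l}\rho$ and
\[
 f_l:=\rho_l^{-2q}\sup\Big\{\int_{|z|\le\rho_l}|u|^2\;:\;u\in Y,\ \|u\|\le1\Big\}<\infty .
\]
Take $r=\rho_l$ in (\ref{iter}). Both $u$ and $Tu$ lie in the unit ball of $Y$. A decomposition into dyadic shells therefore bounds the last integral by
\[
 C\rho^{1-2q}+C\sum_{j=0}^l\rho_jf_j\le C\rho^{1-2q}+C\rho\max_{j\le l}f_j .
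\]
Since $P\rho^2=\e^2$, this gives
\[
 f_l\le C\rho^{-2q}+C\e^2\max_{j\le l}f_j .
\]
We fix $\e$ so that $C\e^2\le\frac12$. Then $f_l\le C\rho^{-2q}\le CP^q$ for all $l$. This proves the second inequality of the proposition for radii up to $\rho/2$. For larger radii it is trivial. \qed

\section{Second localization: proof of Proposition \ref{prop:count}}\label{sec:second}

We may assume that $t\ge r_0^{-2}$. Indeed, raising $t$ to this value preserves the hypotheses. Since $\Theta_h+2t\om\ge\om$, it changes the right hand side of (\ref{count}) by a bounded factor. Set
\[
 b:=Kt ,
\]
where $K\ge64$ is a large number to be fixed in Section \ref{sec:end}. Until then all constants are independent of $K$.

\subsection{The auxiliary field and the grid of Gaussians}

Consider the finite dimensional space of real harmonic $2$-forms on $X$. It contains $b\om$. The forms whose class is $2\pi$ times an integral class make up a lattice of full rank in this space. Each of them is the curvature of a unitary connection on a smooth Hermitian line bundle. Choosing a lattice point nearest to $b\om$, we obtain such a bundle $A$ with
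\begin{equation}\label{A}
 \Theta_A=b\om+\beta,\qquad \|\beta\|_\infty\le C .
\end{equation}
The form $\beta$ need not be of type $(1,1)$. We continue to write $\db$ for the $(0,1)$-part of the connection on $A$ and on its tensor products with holomorphic bundles.

\begin{lemma}\label{lem:gauss}
There are finitely many points $x_j\in X$ and smooth sections $s_j$ of $A$, supported in $B(x_j,t^{-1/2})$, such that everywhere on $X$
\begin{equation}\label{gauss}
 c\le\sum_j|s_j|^2\le C,\qquad \sum_j|\db s_j|^2\le Ct .
\end{equation}
\end{lemma}

The sections have width $b^{-1/2}$. The point of the lemma is that the last bound is of order $t$ and not of order $b$.

\begin{proof}
Let $\{x_j\}$ be a maximal set of points with mutual distances at least $b^{-1/2}$. In the coordinates of Section \ref{sec:coord} centered at $x_j$, trivialize $A$ by parallel transport along rays. Then $\nabla=d+a$, where $a$ is the Poincar\'e gauge of $da=-i\Theta_A$. By (\ref{normal}) and (\ref{A}) we have $\Theta_A=b\om_0+O(1+b|z|^2)$. Hence
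\[
 a=\frac b2\sum_{p=1}^n(z_p\,d\bar z_p-\bar z_p\,dz_p)+O(|z|+b|z|^3).
\]
In this unitary frame define
\[
 s_j:=\zeta(16t|z|^2)\,e^{-b|z|^2/2}.
\]
Its support lies in $\{|z|\le t^{-1/2}/2\}\subset B(x_j,t^{-1/2})$.

In $\db s_j$ the derivative of the Gaussian cancels the main term of $a^{0,1}$. Only the derivative of the cutoff and the error in $a$ remain, so
\[
 |\db s_j|\le C\big(\sqrt t+|z|+b|z|^3\big)e^{-b|z|^2/2}\le C\sqrt t\,e^{-b|z|^2/4}.
\]
A ball of radius $Rb^{-1/2}$ contains at most $C(1+R)^{2n}$ of the points $x_j$. Summing the Gaussian factors gives the two upper bounds in (\ref{gauss}).

By maximality, each point of $X$ is within distance $b^{-1/2}$ of some $x_j$. At such a point $|z|\le2b^{-1/2}$, and the cutoff equals $1$ because $K\ge64$. Thus $|s_j|\ge e^{-2}$ there, which gives the lower bound.
\end{proof}

\subsection{The Dirac operator with the increased field}

Let $W:=K_X^{-1}\otimes G\otimes L\otimes A$, and consider the self-adjoint elliptic operator
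\[
 \D:=\db+\db^*
\]
on $W$-valued forms of types $(n,p)$, $0\le p\le n$. It exchanges even and odd $p$. The forms with $p=0$ are the sections of $G\otimes L\otimes A$, and on them $\D=\db$. Let $\Pi$ be the orthogonal projection onto $\ker\D$.

\begin{lemma}\label{lem:gap}
If $K$ is large enough, depending only on $(X,\om)$ and $G$, then
\begin{equation}\label{gap}
 \|(1-\Pi)\xi\|^2\le\frac2b\,\|\D\xi\|^2\qquad\text{for all }\xi\in W^{1,2},
\end{equation}
and
\begin{equation}\label{ker}
 \dim\ker\D\le C\int_X(\Theta_h+b\om)^n .
\end{equation}
\end{lemma}

\begin{proof}
The K\"ahler identities $[\Lambda,\partial]=i\db^*$ and $[\Lambda,\db]=-i\partial^*$ hold for every unitary connection, as one sees in a frame that is parallel at the given point. Moreover, $\partial\db+\db\partial=-i\Theta_W^{1,1}$. The Jacobi identity therefore gives (\ref{BKN}) for $W$, with $\Theta_W^{1,1}$ in the curvature term. Since $\Theta_h\ge-t\om$, it follows from (\ref{qsum}) and (\ref{A}) that
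\[
 \db\db^*+\db^*\db\ge p(b-t)-C\qquad\text{on $(n,p)$-forms.}
\]

The operator $\D^2$ differs from $\db\db^*+\db^*\db$ by $\db^2+(\db^2)^*$. All factors of $W$ other than $A$ are holomorphic, so $\db^2$ is multiplication by $-i\beta^{0,2}$ and has norm at most $C$. For large $K$ we conclude that
\[
 \D^2\ge b-t-C\ge b/2\qquad\text{on forms with odd $p$.}
\]
If $\xi$ is an even eigenform of $\D^2$ with a nonzero eigenvalue, then $\D\xi$ is an odd eigenform with the same eigenvalue. So $\D^2$ has no spectrum in $(0,b/2)$, which is (\ref{gap}).

There are no odd zero modes, so the Atiyah--Singer index theorem \cite{AS} gives
\[
 \dim\ker\D=\int_X\mathrm{Td}(X)\,\mathrm{ch}(G)\,\exp\frac{\Om_b+\beta}{2\pi},
 \qquad \Om_b:=\Theta_h+b\om\ge\om .
\]
The top degree part of the integrand is $\sum_{j=0}^n\Om_b^j\wedge\gamma_j$, where $\gamma_j$ has degree $2(n-j)$ and $\|\gamma_j\|_\infty\le C$. Diagonalizing $\Om_b$ at a point, we see that
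\[
 |\Om_b^j\wedge\gamma_j|\le C\,\Om_b^j\wedge\om^{n-j}\le C\,\Om_b^n .
\]
This proves (\ref{ker}).
\end{proof}

\subsection{Counting the localized states}\label{sec:end}

Let $v_1,\dots,v_N$ be an orthonormal basis of $V$. The localized states are the sections
\[
 \xi_{jl}:=v_l\otimes s_j
\]
of $G\otimes L\otimes A$. The magnetic localization formula now takes the form
\[
 \D\xi_{jl}=\db v_l\otimes s_j+v_l\otimes\db s_j .
\]
From Lemma \ref{lem:gauss} and the first inequality in (\ref{hyp}) we get
\[
 \sum_{j,l}\|\xi_{jl}\|^2\ge c_1N,\qquad \sum_{j,l}\|\D\xi_{jl}\|^2\le C_1tN ,
\]
with $c_1,C_1$ independent of $K$. We now fix $K\ge4C_1/c_1$ so large that Lemma \ref{lem:gap} applies. By (\ref{gap}),
\begin{equation}\label{lower}
 \sum_{j,l}\|\Pi\xi_{jl}\|^2\ge\Big(c_1-\frac{2C_1}{K}\Big)N\ge\frac{c_1}2\,N .
\end{equation}

Next we bound the same sum from above. Let $\phi\in\ker\D$ have norm one. Since $s_j$ is supported in $B(x_j,t^{-1/2})$, the Schwarz inequality and the second inequality in (\ref{hyp}) give
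\[
 \sum_l|\langle\xi_{jl},\phi\rangle|^2
 =\sup_{v\in V,\ \|v\|\le1}|\langle v\otimes s_j,\phi\rangle|^2
 \le m\int|s_j|^2|\phi|^2 .
\]
By (\ref{gauss}), the sum of these terms over $j$ is at most $Cm$. Letting $\phi$ run through an orthonormal basis of $\ker\D$, we obtain
\begin{equation}\label{upper}
 \sum_{j,l}\|\Pi\xi_{jl}\|^2\le Cm\dim\ker\D .
\end{equation}
Finally, $\Theta_h\ge-t\om$ implies $\Theta_h+b\om\le K(\Theta_h+2t\om)$. Thus (\ref{count}) follows from (\ref{lower}), (\ref{upper}) and (\ref{ker}). \qed

\appendix
\section{Proofs of the remaining statements}

\subsection{Proof of Lemma \ref{lem:sing} on singular metrics}\label{app:sing}

A related study of $*u$ for singular metrics, by a different approximation, is contained in the hard Lefschetz theorem of \cite{DPS01}.

Let $\cL^q$ be the sheaf of measurable $(n,q)$-forms $u$ with values in $E\otimes L$ such that $|u|_h^2$ and $|\db u|_h^2$ are locally integrable, and let $\cL^{-1}=0$. By H\"ormander's estimates, $(\cL^\bullet,\db)$ is a fine resolution of the coherent sheaf $K_X\otimes E\otimes L\otimes\cI(h)$, see \cite[Section 5]{D96}.

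The global sections of $\cL^q$ form a Hilbert space in the graph norm. The range $\db\cL^{q-1}(X)$ has finite codimension in the space of closed forms in $\cL^q(X)$, so it is closed. Its orthogonal complement $Y$ in that space is therefore isomorphic to the cohomology group. We show that $Y$ satisfies (\ref{low}) with $T=0$ and $P=C\lambda$.

The inequality is linear in $w$. By a partition of unity we may assume that $w$ has compact support in a coordinate ball $U$, near whose closure $L$ is trivial and $\om=\ddb\chi$. There $h=e^{-\varphi}$ with $\varphi+\lambda\chi$ plurisubharmonic. Convolution of this function yields smooth $\varphi_l$ decreasing to $\varphi$ near $\overline U$, with $\ddb\varphi_l\ge-\lambda\om$. An index $l$ or $h$ on a norm will indicate the weight $e^{-\varphi_l}$ or $e^{-\varphi}$. All norms below are taken over $U$.

Fix $u\in Y$. Let $\cG$ be the Hilbert space of $(n,q-1)$-forms $g$ on $X$ that are supported in $\overline U$ and for which $g$ and $\db g$ are square integrable with respect to a smooth metric. Let $g_l\in\cG$ minimize
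\[
 J_l(g):=\|u+\db g\|_l^2+\|g\|_l^2 ,
\]
and put $u_l:=u+\db g_l$. The Euler--Lagrange equation gives
\begin{equation}\label{pyth}
 \|u\|_l^2=J_l(g_l)+\|\db g_l\|_l^2+\|g_l\|_l^2 ,
\end{equation}
and
\begin{equation}\label{EL}
 \db u_l=0,\qquad \db_l^*u_l=-g_l\qquad\text{in }U,
\end{equation}
where $\db_l^*$ is the formal adjoint for the weight $e^{-\varphi_l}$.

By (\ref{pyth}), the sequence $g_l$ is bounded in $\cG$. We pass to a subsequence with a weak limit $g$. The weights increase with $l$, so for each fixed $l_0$ we have $J_{l_0}(g)\le\liminf_lJ_l(g_l)$. Letting $l_0\to\infty$ gives
\[
 \|u+\db g\|_h^2+\|g\|_h^2\le\liminf_lJ_l(g_l)\le\|u\|_h^2 .
\]
In particular $g\in\cL^{q-1}(X)$. Hence $u$ is orthogonal to $\db g$, and the left hand side is at least $\|u\|_h^2$. Returning to (\ref{pyth}), we conclude that
\begin{equation}\label{small}
 \|u_l-u\|_l+\|g_l\|_l\to0 .
\end{equation}

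By (\ref{EL}) and elliptic regularity, $u_l\in W^{1,2}_{\rm loc}(U)$. Since $w$ has compact support in $U$, the identity (\ref{twist}) applies to $u_l$ with the weight $e^{-\varphi_l}$. Its right hand side tends to zero by (\ref{EL}) and (\ref{small}). Therefore
\[
 \int w|\db{*u_l}|_l^2\le\int\big\langle[\ddb w,\Lambda]u_l,u_l\big\rangle_l+C\lambda\int w|u_l|_l^2+o(1).
\]
By (\ref{small}) and dominated convergence, the two integrals on the right converge to the same integrals for $u$ and $h$.

It follows that $\db{*u_l}$ is locally bounded in $L^2$ on $\{w>0\}$, and it converges weakly there to $\db{*u}$. Freezing the weight at $l_0$ and then letting $l_0\to\infty$, as above, we find
\[
 \int w|\db{*u}|_h^2\le\liminf_l\int w|\db{*u_l}|_l^2 .
\]
This proves (\ref{low}). Every point of $X$ lies in $\{w>0\}$ for some such $w$, so it also shows that $\db{*u}$ is square integrable. \qed

\subsection{Proof of Corollary \ref{cor:nef} on coherent sheaves}\label{app:coh}

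Write $\nu=\nu(L)$. We argue by induction on $d$, the case $d=0$ being trivial. The cohomology vanishes in negative degrees and in degrees above the dimension of the support, so the estimate may be used for all integers $q$.

The estimate passes from the outer terms of a short exact sequence to the middle term. We filter $\cF$ by products of the ideal sheaves of the irreducible components of its support, and apply the induction hypothesis to the torsion subsheaves of the quotients. This reduces the problem to a torsion free sheaf $\cF$ on a reduced irreducible subvariety $S$ of dimension $d$.

There is a proper modification $\pi:\widetilde S\to S$ such that $\widetilde S$ is a compact K\"ahler manifold and $E:=\pi^*\cF/\text{torsion}$ is locally free. Indeed, a coherent sheaf becomes locally free modulo torsion after a modification \cite{Ro}. Subvarieties of $X$ and their modifications belong to Fujiki's class $\mathcal C$ \cite{Fj}, and every irreducible space in this class has a smooth K\"ahler modification \cite{Va}.

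The bundle $\pi^*L$ is nef, and $c_1(\pi^*L)^{\nu+1}=0$. Hence (\ref{eq:nef}) gives
\begin{equation}\label{up}
 h^q(\widetilde S,E\otimes\pi^*L^k)=O\big(k^{\min\{\nu,\,d-q\}}\big).
\end{equation}
By the Leray spectral sequence,
\[
 h^q(S,\pi_*E\otimes L^k)\le h^q(\widetilde S,E\otimes\pi^*L^k)
 +\sum_{j\ge1}h^{q-j-1}(S,R^j\pi_*E\otimes L^k).
\]
For $j\ge1$ the coherent sheaf $R^j\pi_*E$ is supported where the fibers of $\pi$ have dimension at least $j$. The preimage of this set has dimension at most $d-1$, so the set itself has dimension at most $d-1-j$. Since $(d-1-j)-(q-j-1)=d-q$, the induction hypothesis bounds each term of the sum as in (\ref{up}).

Finally, the natural map $\cF\to\pi_*E$ is injective, and its cokernel $\cQ$ has support of dimension at most $d-1$. Therefore
\[
 h^q(S,\cF\otimes L^k)\le h^q(S,\pi_*E\otimes L^k)+h^{q-1}(S,\cQ\otimes L^k)
 =O\big(k^{\min\{\nu,\,d-q\}}\big).
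\]
This completes the induction. \qed

\end{document}
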